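\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
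\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Minimal surface doublings without nondegeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chu and Stern proved that, for a generic metric on a closed $3$-manifold, every two-sided embedded minimal surface of index one is a multiplicity two limit of embedded minimal surfaces. We study arbitrary metrics, where the surface may have Jacobi fields of any kind. We prove that an isolated unstable minimal surface can be doubled, with any large number of necks, as soon as its local Morse homology is nonzero, and that the same holds for some member of a compact family. The statement without this hypothesis is false, even in positive curvature and index one: it fails along a hypersurface in the space of metrics on $S^3$. In nullity one, we also double surfaces with vanishing local homology under a sign condition.
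\end{abstract}

\maketitle

\section{Introduction}

Much of the existence theory for minimal surfaces was first developed for generic metrics, for which no minimal surface has a Jacobi field \cite{Whi91,Whi17}. Yau's conjecture, for instance, was proved generically in \cite{IMN18} before Song settled it for all metrics \cite{Son23}. For gluing constructions the passage to arbitrary metrics is less clear, since they begin by inverting the Jacobi operator of the surface to be modified.

This paper concerns Kapouleas's \emph{doubling} construction \cite{KY10,Kap11,Kap17}, in which two nearby copies of a minimal surface $\Sigma$ are joined by many small catenoidal necks. Kapouleas and McGrath \cite{KM23} reduced it to the construction of suitable singular solutions of the Jacobi equation, when the Jacobi operator is invertible, possibly after imposing symmetries. They expected a general theorem asserting that every $\Sigma$ with $|A|^2+\Ric(\nu,\nu)>0$ has infinitely many doublings. Chu and Stern \cite{CS25} then identified the balancing conditions as the critical point equation of a Coulomb-type energy. They deduced that for a generic metric, every two-sided embedded minimal surface of index one has doublings with $n$ necks, along some sequence of integers $n$.

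Our goal is to find out what survives when the metric is arbitrary. All minimal surfaces below are closed, connected and embedded, and may be one-sided. We write
\[
V=|A|^2+\Ric(\nu,\nu),\qquad J=-\Delta-V,
\]
and let $J$ act both on functions and on normal fields. We call $\Sigma$ \emph{unstable} if $J$ has a negative eigenvalue on functions. For one-sided $\Sigma$, this means that the two-sided double cover is unstable. A \emph{doubling with $n$ necks} consists of a two-sheeted graph over the complement of $n$ small discs in $\Sigma$, or in a small perturbation of $\Sigma$, together with $n$ approximately catenoidal necks. It is connected and has Euler characteristic $2\chi(\Sigma)-2n$.

An \emph{isolated family} is a compact, connected and open subset $\cS$ of the space of minimal surfaces in $(N,g)$, with the smooth topology. The basic example is a single isolated surface. Near $\cS$, the area functional reduces to a smooth function $a$ of finitely many variables. We call $\cS$ \emph{essential} if the local Morse homology of $a$ at $\cS$ is nonzero (Definition \ref{def:ess}). For a single surface, this says that some critical group in the sense of \cite{GM69} does not vanish.

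\begin{thm}\label{thm:main}
Let $(N,g)$ be any closed Riemannian $3$-manifold, and let $\cS$ be an essential isolated family of unstable minimal surfaces. Then for every sufficiently large $n$ there are $\Sigma_n\in\cS$ and an embedded minimal doubling $M_n$ of $\Sigma_n$ with $n$ necks, such that
\[
\area(M_n)<2\area(\Sigma_n)
\]
and the varifold distance from $M_n$ to $2\Sigma_n$ tends to zero. In particular, $M_n\to2\Sigma$ if $\cS=\{\Sigma\}$.
\end{thm}

There is no restriction on the index, the nullity or the sign of $V$. The Jacobi fields need not be integrable, and $a$ may be constant to infinite order at $\cS$. The first case of the next corollary contains the existence theorem of \cite{CS25}.

\begin{cor}\label{cor:main}
An unstable minimal surface $\Sigma$ is the varifold limit, with multiplicity two, of embedded minimal doublings with $n$ necks, where $n$ runs through all large integers, in each of the following cases.
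\begin{enumerate}
\item $\Sigma$ is isolated and $\nabla a$ has nonzero local degree. This holds if $\Sigma$ is nondegenerate, or if $a$ has a local maximum or minimum at $\Sigma$.
\item $\Sigma$ is an isolated one-sided local minimizer of area.
\item Every Jacobi field of $\Sigma$ is induced by a Killing field of $N$.
\end{enumerate}
Moreover, if unstable minimal surfaces form a closed connected manifold $\cS$ to which all their Jacobi fields are tangent, then some member of $\cS$ is a multiplicity two limit of embedded minimal doublings.
\end{cor}

One would like to delete the word ``essential'' from Theorem \ref{thm:main}. This is impossible, because of an obstruction of Kazdan--Warner type \cite{KW74}.

\begin{thm}\label{thm:obstr}
Let $\Sigma$ be two-sided and totally geodesic, and set $\kappa=-(\nabla_\nu\Ric)(\nu,\nu)$. Suppose that $Jf=0$ and $\kappa f>0$ almost everywhere. Then every stationary $2$-varifold supported in a small neighborhood of $\Sigma$ is supported in $\Sigma$. The same holds for any minimal surface $\Sigma'$ of a metric $g'$, with a Jacobi field $f'$, such that $(g',\Sigma',f')$ is smoothly close to $(g,\Sigma,f)$. In particular:
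\begin{enumerate}
\item For every $\delta>0$, the equator $\{x_4=0\}$ in $(S^3,e^{2\delta x_1x_4^3}g_{\rm round})$ has index one and $V\equiv2$, but is not a varifold limit, with any multiplicity, of other minimal surfaces.
\item There is a smooth hypersurface of positively curved metrics on $S^3$, each of which has a minimal sphere of index one and nullity one that is not such a limit.
\end{enumerate}
\end{thm}

Thus the general doubling theorem envisaged in \cite{KM23} needs some hypothesis on the kernel of $J$. Vanishing of the local homology does not by itself prevent doubling, however. Suppose that $\Sigma$ is isolated and that its Jacobi fields are the multiples of $f\neq0$. If $a$ has a local extremum at $\Sigma$, Corollary \ref{cor:main} applies. Otherwise $a$ is strictly monotone, and we may assume that it increases in the direction of $f$.

\begin{thm}\label{thm:fold}
In this monotone case, assume that $V>0$ and that the first variation of $\int_\Sigma(|A|^2+\Ric(\nu,\nu))$ in the direction $f$ is positive. Then the conclusion of Theorem \ref{thm:main} holds for $\cS=\{\Sigma\}$.
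\end{thm}

\begin{remark}
For the simplest degenerate critical point, $a(\xi)=a(0)+c\xi^3+\cdots$, both behaviors occur with the same Jacobi operator; see Remark \ref{rem:both}.
\end{remark}

\subsection{Main ideas: the doubling theorem}
The energy of \cite{CS25} is built from the Green's function of $J$, which need not exist here. We use instead a nonlinear problem for the half-distance $w$ between the sheets, in which each neck contributes the area excess of a half-catenoid. Its minimizer is unique and positive, whatever the index and kernel of $J$. This gives embeddedness, and defines an energy $\cE$ of the neck positions $\bp$. Positivity plays a similar role in the eigenvalue optimization of \cite{KKMS24}.

The kernel also obstructs moving the two sheets together. To deal with this, we include $\cS$ in a finite-dimensional family $\Sigma_\xi$, each member of which is exactly minimal for a conformal metric. A gluing argument, organized along the lines of \cite{Kap17,KM23}, then produces a function
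\[
F(\xi,\bp)\approx 2a(\xi)-\cE(\xi,\bp)
\]
whose critical points with small $\cE$ are minimal doublings for the original metric.

\subsection{Main ideas: variational theory and proof of the main theorems}
We cannot simply minimize $\cE$ in $\bp$, because the minimum need not be differentiable in $\xi$, and the critical point sought is in general a saddle. We apply Morse theory on a bundle of configuration spaces over the $\xi$ variables. This yields a critical point whose index is bounded independently of $n$. Since the logarithm is harmonic, each pair of necks that are too close together creates an unstable direction, as in Earnshaw's theorem. So bounded index forces most necks to be well separated, and a packing argument then shows that the necks are exponentially small, as the gluing requires.

\subsection{Discussion and future directions}
We do not obtain a necessary and sufficient condition for inessential surfaces. Even in nullity one, there is a gap between the integral sign condition of Theorem \ref{thm:fold} and the pointwise one of Theorem \ref{thm:obstr}. For a family, we do not identify the member that is doubled. Unlike \cite{CS25}, we make no claim about the limiting distribution of the necks.

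\subsection{Organization}
Section \ref{sec:energy} introduces $a$ and $\cE$ and states the doubling theorem, which is proved in Section \ref{sec:glue}. Section \ref{sec:index} contains the estimates for critical points, and Section \ref{sec:proofs} the proofs of the results above.

\section{Basic properties of the reduced area and the interaction energy}\label{sec:energy}

\subsection{The reduced area}\label{sub:red}
Let $\cS$ be an isolated family. For $\rho\in C^\infty(N,\R^k)$, set $\cC(S)=\int_S\rho\,dA_g$. We call $\rho$ \emph{admissible} if for every $\Sigma\in\cS$ the operator
\begin{equation}\label{eq:border}
(v,\lambda)\mapsto\Big(Jv-\lambda\cdot\nabla^\perp\rho,\ \int_\Sigma\langle v,\nabla^\perp\rho\rangle\Big)
\end{equation}
is invertible, where $v$ is a normal field and $\lambda\in\R^k$. If $\cS=\{\Sigma\}$, we take the components of $\rho$ to vanish on $\Sigma$, with gradients forming an orthonormal basis of Jacobi fields. In general, by compactness we can choose $\rho$ so that on each $\Sigma\in\cS$, $J$ is positive on the orthogonal complement of the fields $\nabla^\perp\rho_i$. A generic small perturbation of $\rho$ makes these fields linearly independent on every $\Sigma\in \cS$, and then $\rho$ is admissible. Indeed, $\cS$ is locally contained in finite-dimensional manifolds, while dependence on a given surface is a condition of infinite codimension.

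By the implicit function theorem, the pairs $(S,\lambda)$ near $\cS\times\{0\}$ with $S$ critical for $\area-\lambda\cdot\cC$ form a $k$-manifold $\Xi$. The values $\xi=\cC(S)$ are local coordinates on $\Xi$, which is therefore orientable. We write its points as $(\Sigma_\xi,\lambda(\xi))$ and set $a(\xi)=\area_g(\Sigma_\xi)$. Then $da=\lambda$, and $\Sigma_\xi$ is minimal for the metric
\[
g_\xi=(1-\lambda(\xi)\cdot\rho)\,g .
\]
After shrinking $\Xi$, the critical set of $a$ is $\cS$. By Sard's theorem, $a$ has a constant value $a_0$ on $\cS$, so $\cS$ is an isolated invariant set of the gradient flow. Hence it has arbitrarily small \emph{blocks} \cite{WY73,Con78}. These are compact neighborhoods $D$ with corners, with $\partial D=D^+\cup D^-$, such that $\nabla a$ points strictly outward along $D^+$ and strictly inward along $D^-$. The groups $H_*(D,D^-)$ do not depend on the block.

\begin{definition}\label{def:ess}
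$\cS$ is \emph{essential} if $H_*(D,D^-;\mathbb Z)\neq0$ for some admissible $\rho$.
\end{definition}

\subsection{The interaction energy}
Assume from now on that the members of $\cS$ are unstable. Until Section \ref{sec:proofs}, geometric quantities on and near $\Sigma_\xi$ refer to $g_\xi$. Shrinking $\Xi$, we may assume that their bounds are uniform in $\xi$, that $\lambda_1(J)\le-c<0$, and that \eqref{eq:border} is uniformly invertible when $\nabla^\perp\rho$ is replaced by the first variation $\mathbf f$ of $\cC$ at $\Sigma_\xi$.

Fix $\gamma>0$, to be chosen small in Lemma \ref{lem:index}. Let $n$ be large, and put
\[
r=e^{-\gamma n},\qquad X_n=\{z=(\xi,\bp):\ \xi\in\Xi,\ \bp\in\Sigma_\xi^n,\ d(p_i,p_j)>\tfrac12n^{-4}\text{ for }i\ne j\}.
\]
We write $X\lesssim Y$ or $X=O^*(Y)$ if $|X|\le Cn^CY$. Constants may depend on $\gamma$ unless we say otherwise. All our estimates remain valid if $\frac12$ is replaced by $\frac13$ in the definition of $X_n$.

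For $0<y\le r^2$, let $\tau(y)$ be the small solution of
\[
y=\tau\log(2r/\tau).
\]
Extend $\tau$ smoothly to all $y>0$ so that $\tau(y)/y$ is bounded and strictly increasing. Set $U(y)=2\pi\int_0^{|y|}\tau$. Then $U$ is convex, and $U=\pi\tau y-\frac\pi2\tau^2$ for $0<y\le r^2$. Fix a smooth convex function $b\ge0$ on $[0,\infty)$, with $b=0$ on $[0,1]$ and $b'\to\infty$. Let $\sigma_i$ be the uniform probability measure, in normal coordinates, on $\partial B_r(p_i)$. For $v\in H^1(\Sigma_\xi)$, define
\[
\Phi(v)=\frac12\int(|\nabla v|^2-Vv^2)+\sum_i\int U(v)\,d\sigma_i+\frac{r^6}2\,b\Big(r^{-6}\int v^2\Big),
\qquad \cE(z)=-2\min\Phi .
\]
The last term in $\Phi$ only ensures that the minimum exists for every configuration. It will vanish at the critical points that we find.

To differentiate in $z$, we pull back to a fixed surface by diffeomorphisms that preserve normal coordinates on the discs $B_{n^{-5}}(p_i)$, and agree with a local trivialization of the family $\Sigma_\xi$ outside the discs of twice this radius. The measures $\sigma_i$ are then fixed, and the pulled back metric and potential have $z$-derivatives $O^*(1)$.

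\begin{lem}\label{lem:basic}
$\Phi$ has a unique positive minimizer $w$, which depends smoothly on $z$ and solves
\begin{equation}\label{eq:w}
(J+\mu)w=-2\pi\sum_i\tau(w)\sigma_i,\qquad 0\le\mu\le|\lambda_1(J)|.
\end{equation}
Put $\eps=\|w\|_{L^2}$ and $\tau_i=\int\tau(w)\,d\sigma_i$. Then $\mu=0$ if $\eps\le r^3$, and the following hold.
\begin{enumerate}
\item $e^{-Cn}\le\eps\le Cr^3$, \ $e^{-C\sqrt{\log n}}\eps\le w\le C\eps$, \ and $c/n\le\tau(w)/w\le1/(\gamma n)$.
\item $\eps^2\lesssim\cE\lesssim\eps^2$, and $\cE=\pi\sum\tau_i^2+O^*(r\eps^2)$ if $\eps\le r^3$.
\item With $d=d(p_i,\cdot)$, we have $w=\tau_i\log(2\max(d,r)/\tau_i)+O^*(\eps\max(d,r))$ for $d\le n^{-5}$. For $d\ge\frac32r$, the $j$th derivatives of the error are $O^*(\eps d^{1-j})$.
\item The operator $\cA=J+\mu+2\pi\sum\tau'(w)\sigma_i$ satisfies $\|v\|_{H^1}^2\lesssim\langle v,\cA v\rangle$. For each fixed $j$, we have $\|D_z^jw\|_{H^1}\lesssim\eps$ and $|D_z^j\cE|\lesssim\eps^2$.
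\end{enumerate}
\end{lem}

\begin{proof}
$\Phi$ is coercive. Its minimum is negative, since $\lambda_1(J)<0$ and $U(y)=o(y^2)$ at $0$. As $\Phi(|v|)=\Phi(v)$, there is a nonnegative minimizer, which is positive by the maximum principle. It is unique because $\Phi$ is strictly convex in $v^2$; compare \cite{BO86}. Equation \eqref{eq:w} holds with $\mu=b'(r^{-6}\eps^2)$. Testing it with a positive first eigenfunction $\phi_1$ bounds $\mu$, and so gives $\eps\le Cr^3$. Since $-\Delta w\le Cw$, we get $w\le C\eps$. Therefore $w/\tau(w)=\log(2r/\tau(w))\ge\gamma n$.

The function $u=\log w$ satisfies
\[
\Delta u+|\nabla u|^2=\mu-V+2\pi\sum_i\frac{\tau(w)}w\,\sigma_i .
\]
Integration gives $\int|\nabla u|^2\le C$. A disc of radius $n^{-5}$ meets at most one circle, whose term on the right has logarithmic potential at most $C\log(1/r)/(\gamma n)\le C$. So the value of $u$ at the center is at least its average over the disc, minus $C$. By the Dirichlet bound, this average is within $C\sqrt{\log n}$ of the mean $\bar u$ over $\Sigma_\xi$. The Moser--Trudinger inequality gives $\eps\le Ce^{\bar u}$, and the lower bound for $w$ follows.

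Equation \eqref{eq:w} implies the identity
\begin{equation}\label{eq:gs}
\langle v,(J+\mu)v\rangle+2\pi\sum_i\int\frac{\tau(w)}w\,v^2\,d\sigma_i=\int w^2\,|\nabla(v/w)|^2 .
\end{equation}
If $\mu=0$, taking $v=\phi_1$ shows that $\tau(w)/w\ge c/n$ somewhere, so $\eps\ge e^{-Cn}$. If $\mu>0$, then $\eps>r^3$. This completes the proof of (1).

For (3), subtract from $w$ the potential of $-2\pi\tau(w)\sigma_i$ with respect to a local Green's function of $J+\mu$. The difference solves the homogeneous equation on $B_{2n^{-5}}(p_i)$. Hence, in normal coordinates,
\[
w(x)=\text{const}+\int\tau(w(y))\log|x-y|\,d\sigma_i(y)+O^*(\eps\max(d,r)).
\]
On the circle, the integral oscillates by at most $C\osc\tau(w)\le (C/n)\osc w$. So $\osc w\lesssim\eps r$ there, and (3) follows. Testing \eqref{eq:w} with $w$ gives
\[
\cE=\pi\sum_i\int\tau(w)^2\,d\sigma_i+r^6\big(tb'(t)-b(t)\big),\qquad t=r^{-6}\eps^2,
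\]
which proves (2).

Finally, $\tau'(w)-\tau(w)/w\ge\log(2r/\tau(w))^{-2}\ge cn^{-2}$. Together with \eqref{eq:gs}, (1) and the Poincar\'e inequality for $v/w$, this bounds $\|v\|_{L^2}^2$, and hence $\|v\|^2_{H^1}$, in terms of $\langle v,\cA v\rangle$. The Hessian of $\Phi$ at $w$ is at least $\cA$. The trace maps $H^1\to L^q(\sigma_i)$ have norm $O^*(1)$ for each finite $q$. So after modifying $U$ away from the range of $w$, the function $(z,v)\mapsto\eps^{-2}\Phi(\eps v)$, with $\eps$ frozen, has derivatives $O^*(1)$ at $w/\eps$. Implicit differentiation gives (4) and the smoothness in $z$.
\end{proof}

\subsection{Statement of the doubling theorem}

\begin{thm}\label{thm:glue}
For $n$ large there is a smooth function $F$ on $X_n$ with
\begin{equation}\label{eq:F}
|D^j_z(F-2a+\cE)|\lesssim r^{1/3}\eps^2,\qquad j=0,1,2,
\end{equation}
and with the following property. If $z$ is a critical point of $F$ at which $\eps\le r^4$, then $(N,g)$ contains an embedded minimal doubling of $\Sigma_\xi$ with $n$ necks. It has area $F(z)$ and lies within distance $C\eps$ of $\Sigma_\xi$.
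\end{thm}

\section{Proof of Theorem \ref{thm:glue}}\label{sec:glue}

\subsection{The initial surfaces}
Fix $z$ with $\eps<r^3$, and use Fermi coordinates $(x,t)$ about $\Sigma=\Sigma_\xi$. The sign of $t$ may be only locally defined; nothing below depends on it. Near $p_i$, take $x$ to be normal coordinates and write $d=|x|$. In these coordinates consider the catenoid
\[
(s,\theta)\mapsto(\tau_i\cosh s\;e^{\sqrt{-1}\theta},\ \tau_is),\qquad\text{with Euclidean normal }\nu_i=(-\sech s\;e^{\sqrt{-1}\theta},\ \tanh s).
\]
Let $\chi_i$ be a cutoff equal to $1$ for $d\le2r$ and to $0$ for $d\ge4r$. The initial surface $M_0$ is the catenoid for $d\le2r$. Elsewhere it consists of the graphs
\[
t=\pm\big(\chi_i\,\tau_i\operatorname{arccosh}(d/\tau_i)+(1-\chi_i)w\big),
\]
which are $t=\pm w$ away from the necks. Put $\hat\nu=\chi_i\nu_i\pm(1-\chi_i)\partial_t$. For a function $\varphi$ on $M_0$, let $M_\varphi=M_0+\varphi\hat\nu$, the sum being taken in coordinates.

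Let $\varrho$ be a smooth weight equal to $d$ for $d\le n^{-5}$ and comparable to $n^{-5}$ elsewhere. Give $M_0$ the metric $\hat g$ equal to $ds^2+d\theta^2$ for $d\le2r$ and to $\varrho^{-2}g_\xi|_\Sigma$ for $d\ge4r$, interpolated by $\chi_i$. It has bounded geometry and area $O^*(1)$. We measure $\varphi$ in $C^{2,\alpha}(\hat g)$ and densities in $C^{0,\alpha}(\hat g)$. Define $\cM$ and $\cN$ by
\[
D\area_{g_\xi}(M_\varphi)[\dot\varphi]=\int\cM(\varphi)\dot\varphi\,dA_{\hat g},\qquad D\cC(M_\varphi)[\dot\varphi]=\int\cN(\varphi)\dot\varphi\,dA_{\hat g}.
\]
Put $\cL=D\cM(0)$ and $J_0=-\partial_s^2-\partial_\theta^2-2\sech^2s$.

For nearby $z$ we identify the initial surfaces by keeping $(s,\theta)$ fixed near each neck. This amounts to composing the diffeomorphisms of Section \ref{sec:energy} with a dilation by the ratio of the waist radii, cut off at scale $n^{-5}$.

\begin{lem}\label{lem:init}
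The following estimates hold.
\begin{enumerate}
\item $\|\cM(0)\|+|\cC(M_0)-2\xi|\lesssim r\eps$.
\item Up to errors $O^*(r^{1/2})$, we have $\cL=J_0$ and $\cN(0)=0$ for $d\le4r^{1/2}$, and $\cL=\varrho^2J$ and $\cN(0)=\pm\varrho^2\mathbf f$ for $d\ge2r$.
\item For $\|\varphi\|\le r^{1/2}\eps$ and $j+l\le4$, the derivatives $D_z^jD_\varphi^l$ of
\[
\eps^{-1}\cM,\qquad\cN,\qquad\eps^{-1}(\cC(M_\varphi)-2\xi),\qquad\eps^{-2}\big(\area_{g_\xi}(M_\varphi)-2\area_{g_\xi}(\Sigma)\big)
\]
are $O^*(\eps^{-l})$, with the normalizing factor $\eps$ frozen.
\item $\area_{g_\xi}(M_0)=2\area_{g_\xi}(\Sigma)-\cE+O^*(r\eps^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\Sigma$ is minimal, the area integrand of a graph $t=v$ is
\begin{equation}\label{eq:graph}
1+\tfrac12(|\nabla v|^2-Vv^2)+O(|v|^3+|v||\nabla v|^2+|\nabla v|^4).
\end{equation}
For $d\ge2r$, the sheets are the graphs of $\pm w+O^*(r\eps)$ in scaled norms, by Lemma \ref{lem:basic}(3), and $Jw=0$ there. The nonlinear terms contribute $O^*(\eps^2+\eps^3/r^2)$ to $\cM(0)$, so $\cM(0)=O^*(r\eps)$.

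For $d\le2r$, the metric is Euclidean up to $O(|t|+d^2)$, and the catenoid has curvature $\tau_i/d^2$. The Christoffel terms in the mean curvature are a smooth function of the point and the tangent plane, which vanishes on $T\Sigma$. So the mean curvature is
\[
O\big((|t|+d^2)\tau_i/d^2+|t|+\tau_i/d\big),
\]
and multiplying by $\varrho^2$ gives $O^*(r\eps)$. In $\cC(M_0)-2\xi$, the terms linear in the height cancel between the two sheets, and the rest is $O^*(r\eps)$. This proves (1).

For (2) and (3), rescale each unit $\hat g$-ball by $\varrho^{-1}$. All the densities become smooth functions of the jets of the rescaled immersion and metric. For $d\le4r^{1/2}$, these jets are within $O^*(r^{1/2})$ of those of a Euclidean catenoid. For $d\ge2r$, the height is $O^*(\eps)$ and $\eps/\varrho\le r^2$. This gives (2).

By Lemma \ref{lem:basic}(4) and interior estimates, the $z$-derivatives of $\tau_i$, and of the heights in scaled norms, are $O^*(\eps)$. On the cores $|s|\le2$ we have $\varrho\lesssim\eps\lesssim\varrho$, so (3) follows there by scaling; the same applies to the discs of $\Sigma$ that the cores replace. Elsewhere $M_\varphi$ is a graph of height $O^*(\eps)$, and we compare each integrand with the pullback of the corresponding one on $\Sigma$. Because $\Sigma_\xi$ is minimal for \emph{every} $\xi$, the density $\cM$ and the excess of $\cC$ vanish at height zero for all $z$, and the excess of area vanishes there to second order. This gives (3).

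For (4), use \eqref{eq:graph}, Green's formula and Lemma \ref{lem:basic}(3). Over the region $d\ge2r$, the area of each sheet exceeds that of its projection by
\[
-\pi\sum_i\tau_i^2\log(4r/\tau_i)+O^*(r\eps^2).
\]
The Euclidean area of the half-catenoid in $d\le2r$ exceeds that of the disc of radius $2r$ by $\pi\tau_i^2\log(4r/\tau_i)-\frac\pi2\tau_i^2+O(\tau_i^4/r^2)$. The metric has no $dx\,dt$ terms and $\Sigma$ is minimal, so the metric corrections to this excess are bounded by the integral of $C(t^2+(|t|+d^2)\tau_i^2/d^2)$, which is $O^*(r\eps^2)$. Now add the two sheets and use Lemma \ref{lem:basic}(2).
\end{proof}

\subsection{The linearized problem}
Fix an even bump function $\beta\ge0$ supported in $[-1,1]$. Let $\psi_i=\beta(s)(\cos\theta,\sin\theta)$ on the $i$th neck.

\begin{lem}\label{lem:lin}
Given a density $E$ and $h\in\R^k$, there is a unique triple $(\varphi,\lambda',c)$, with $\lambda'\in\R^k$ and $c_i\in\R^2$, such that
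\[
\cL\varphi-\lambda'\cdot\cN(0)-\sum_ic_i\cdot\psi_i=E,\qquad\int\cN(0)\varphi\,dA_{\hat g}=h,\qquad\int\psi_i\varphi\,dA_{\hat g}=0 .
\]
It satisfies $\|\varphi\|+|\lambda'|+|c|\lesssim\|E\|+|h|$.
\end{lem}

\begin{proof}
The system is Fredholm of index zero. It therefore suffices to find a linear right inverse of norm $O^*(1)$, up to an error $O^*(r^{1/2})$. Let $\|E\|+|h|=1$.

\emph{Step 1: the necks.} Cut $E$ off between $d=r^{1/2}$ and $d=2r^{1/2}$, obtaining $E_i$, supported in $|s|\le Cn$. On the cylinder we solve $J_0\varphi_i=E_i+c_i\cdot\psi_i$, one Fourier mode at a time.
\begin{itemize}
\item On the modes of order at least two, $J_0$ is coercive in $H^1$.
\item On the mode of order one, it is $-\partial_s^2+1-2\sech^2s$. This is invertible on the $L^2$-complement of its kernel, which is spanned by $\sech s$. We use $c_i$ to make the right side orthogonal to the kernel, and add a kernel element to make $\varphi_i$ orthogonal to $\psi_i$.
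\item On the mode of order zero, we integrate from $s=0$, using the homogeneous solutions $\tanh s$ and $Z=1-s\tanh s$.
\end{itemize}
Together with Schauder estimates, this bounds $c_i$, and $\varphi_i$ on $|s|\le Cn$, by a power of $n$. Cut $\varphi_i$ off between $d=2r^{1/2}$ and $d=4r^{1/2}$. By Lemma \ref{lem:init}(2), it remains to treat a density $E'=O^*(1)$ supported in $d\ge r^{1/2}$.

\emph{Step 2: the sheets.} Split $E'$ into its even and odd parts under the exchange of the sheets. These are a function $E'_e$ and a normal field $E'_o$ on $\Sigma$. Using Lemma \ref{lem:basic}(4) and \eqref{eq:border}, solve
\[
\cA v_e=\varrho^{-2}E'_e,\qquad Jv_o-\lambda'\cdot\mathbf f=\varrho^{-2}E'_o,\qquad2\int\langle v_o,\mathbf f\rangle=h .
\]
The logarithmic potential of $\varrho^{-2}|E'|$ is $O^*(1)$. So $\lambda'$ and the $H^1$ norms of $v_e$ and $v_o$ are $O^*(1)$. So are their suprema, since $J|v_e|\le\varrho^{-2}|E'_e|$ and $J|v_o|\le\varrho^{-2}|E'_o|+C|\lambda'|$. Schauder estimates then bound the scaled norms for $d\ge2r$.

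\emph{Step 3: matching.} Since $E'=0$ for $d<r^{1/2}$, we have $v_o=v_o(p_i)+O^*(r^{1/2})$ on $2r\le d\le4r$, in scaled norms. On the circle $d=r$, we have $\tau'(w)=(\log(2r/\tau_i)-1)^{-1}+O^*(r)$. So the argument for Lemma \ref{lem:basic}(3) gives, on the same annulus,
\[
v_e=q_i\big(\log(2d/\tau_i)-1\big)+O^*(r^{1/2})=-q_iZ+O^*(r^{1/2}),\qquad q_i=O^*(1).
\]
Use $\chi_i$ to glue $v_e\pm v_o$ to the function $v_o(p_i)\tanh s-q_iZ$, which lies in the kernel of $J_0$ and is orthogonal to $\psi_i$. Adding the functions from Step 1, we obtain a solution of the first two equations up to $O^*(r^{1/2})$, and of the third exactly.
\end{proof}

\subsection{Completing the reduction}
By Lemmas \ref{lem:init} and \ref{lem:lin} and the contraction principle, the system
\begin{equation}\label{eq:nl}
\cM(\varphi)-\lambda'\cdot\cN(\varphi)=\sum_ic_i\cdot\psi_i,\qquad\cC(M_\varphi)=2\xi,\qquad\int\psi_i\varphi\,dA_{\hat g}=0
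\end{equation}
has a unique solution with $\|\varphi\|+|\lambda'|+|c|\le r^{1/2}\eps$, and this solution is $O^*(r\eps)$. It is smooth in $z$. Implicit differentiation and Lemma \ref{lem:init}(3) show that its first three $z$-derivatives are $O^*(\eps)$.

The surface $M(z)=M_\varphi$ is embedded. Indeed, $\|\varphi\|$ is exponentially smaller than both the waist radii and the distance between the sheets, by Lemma \ref{lem:basic}(1).

Let $F_1(z)=\area_g(M(z))$. Since $\area_g=\area_{g_\xi}+\lambda(\xi)\cdot\cC$ and $\cC(M(z))=2\cC(\Sigma_\xi)$,
\[
F_1-2a=\area_{g_\xi}(M(z))-2\area_{g_\xi}(\Sigma_\xi).
\]
The $g_\xi$-areas of $M(z)$ and $M_0$ differ by $O^*(r^2\eps^2)$, because $\varphi$ and $\cM$ are $O^*(r\eps)$ along the segment joining them. So $R=F_1-2a+\cE$ satisfies
\[
|R|\lesssim r\eps^2,\qquad|D_z^jR|\lesssim\eps^2\quad(j\le3).
\]
Since $|D_z\eps|\lesssim\eps$, these bounds hold on a ball of radius $n^{-C}$ about any point with $\eps\le r^3/2$. Taylor's formula with step $r^{1/3}$ gives $|D_z^jR|\lesssim r^{1/3}\eps^2$ for $j\le2$. Define
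\[
F=2a-\cE+\eta(\eps/r^3)R,
\]
where $\eta=1$ on $[0,\frac14]$ and $\eta=0$ on $[\frac12,\infty)$. Then \eqref{eq:F} holds, and $F=F_1$ near any point with $\eps\le r^4$.

Suppose that such a point is critical. Moving $p_i$ with unit velocity $v$ leaves $\cC(M(z))$ fixed. It moves the $i$th core with velocity $v+O^*(\eps)$, and the other cores with velocity $O^*(\eps)$. On the cores, the normal of $M(z)$ is $\nu_j+O^*(r)$. So \eqref{eq:nl} gives
\[
0=\partial_{p_i}F_1[v]=-\pi\Big(\int\beta\sech s\,ds\Big)c_i\cdot v+O^*(r)|c| .
\]
Hence $c=0$, and $M(z)$ is critical for $\area_g-(\lambda(\xi)+\lambda')\cdot\cC$. Differentiating in $\xi$ now gives $0=\partial_\xi F_1=2(\lambda(\xi)+\lambda')$. Therefore $M(z)$ is minimal for $g$. \qed

\section{Critical points of bounded index}\label{sec:index}

\subsection{Comparison with a Coulomb energy}
Fix $z=(\xi,\bp)$. In this section only the points move. Choose a multiple $P$ of a spectral projection of $J$ so that $J+P\ge1$, with rank at most $k_1$. The bounds on $P$ and $k_1$ can be taken independent of $\xi$, $n$ and $\gamma$. Let $G=(J+\mu+P)^{-1}$. By Hadamard's parametrix construction, its kernel is smooth off the diagonal, and near the diagonal it has the form $A_1\log d+A_2$, with $A_1,A_2$ smooth and $A_1=-\frac1{2\pi}+O(d^2)$.

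\begin{lem}\label{lem:coul}
There is a function $\cH(\bq)$, defined for $\bq$ near $\bp$, such that at $\bp$ we have $d\cE=d\cH$, and $\Hess\cE\le\Hess\cH$ on a subspace of codimension at most $k_1$. Up to a constant and an error $O^*(r\eps^2)$ in $C^2$,
\begin{equation}\label{eq:H}
\cH(\bq)=4\pi^2\sum_{i\ne j}\tau_i\tau_jG(q_i,q_j)-4\pi\sum_i\tau_i(GPw)(q_i)+\sum_i\tau_i^2h_i(q_i),
\end{equation}
where the $h_i$ have bounded first and second derivatives. Moreover,
\begin{equation}\label{eq:trace}
|\Delta_{q_i}\cH(\bp)|\le C_0\tau_i^2\log(1/\eps),
\end{equation}
with $C_0$ independent of $\gamma$.
\end{lem}

\begin{proof}
Let $\fm_i=2\pi\tau(w)\sigma_i$. Transport it from $p_i$ to $q_i$ using normal coordinates and parallel frames, and let $\fm(\bq)$ be the sum of the transported measures. By the convexity of $U$ and $b$, the functional $\Phi$ for the configuration $\bq$ satisfies
\[
2\Phi(v)\ge\langle v,(J+\mu)v\rangle+2\langle v,\fm(\bq)\rangle+\text{const},
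\]
with equality for $\bq=\bp$ and $v=w$. Apply this to the minimizer $w_\bq$. Add and subtract $\langle w_\bq-w,P(w_\bq-w)\rangle$, and complete the square. We obtain
\[
\cE(\bq)\le\cH(\bq)+\langle w_\bq-w,P(w_\bq-w)\rangle+\text{const},\qquad\cH(\bq):=\big\langle\fm(\bq)-Pw,\,G(\fm(\bq)-Pw)\big\rangle,
\]
with equality at $\bp$. This proves the first assertion. Formula \eqref{eq:H} follows from the form of $G$, the last sum being the self-energies of the measures.

Let $u_i=G(\sum_{j\ne i}\fm_j-Pw)$. Then $\Delta_{q_i}\cH=4\pi\tau_i\Delta u_i(p_i)+O(\tau_i^2)$. By \eqref{eq:w}, $u_i=-w-G\fm_i$. So Lemma \ref{lem:basic}(3) gives $|u_i(p_i)|\le C\tau_i\log(1/\tau_i)$. Near $p_i$, we also have $(J+\mu)u_i=PG\fm_i=O(\tau_i)$. These constants do not involve $\gamma$, and $\log(1/\tau_i)\le2\log(1/\eps)$ for large $n$. This proves \eqref{eq:trace}.
\end{proof}

\subsection{Excluding collisions}
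Let $\tilde d$ agree with the distance near the diagonal of $\Sigma_\xi\times\Sigma_\xi$, and be smooth and positive off the diagonal. Set
\[
\Theta(z)=\sum_{i<j}\big(n^4\tilde d(p_i,p_j)\big)^{-2}.
\]
The set $\{\Theta\le1\}$ lies in $X_n$, and its fibers over $\Xi$ are compact and nonempty. The next proof adapts the convex test functions of \cite[Section 4.2]{CS25}.

\begin{lem}\label{lem:coll}
At every point with $\Theta=1$, there is a variation $Y$ of $\bp$ with $d\Theta[Y]<0<dF[Y]$.
\end{lem}

\begin{proof}
Let $p_1,p_2$ be a closest pair, at distance $\delta$. Then $(n^4\delta)^{-2}\ge n^{-2}$, so $\delta\le n^{-3}$. In an isothermal coordinate $x$ centered at $p_1$, move all the points by the bounded field
\[
Y=\nabla\sqrt{|x|^2+\delta^2},
\]
where the gradient is Euclidean and $Y$ is cut off at a fixed radius. Near $p_1$ this field is the gradient of a convex function, so it does not decrease Euclidean distances. Away from $p_1$ it is uniformly Lipschitz. Therefore each $\log\tilde d(p_i,p_j)$ and each $-G(p_i,p_j)$ has derivative at least $-C$. For the pair $p_1,p_2$, the derivative is at least $c/\delta\ge cn^3$.

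It follows that $d\Theta[Y]\le-cn+C<0$. With $\tau_*=\max\tau_i$, Lemma \ref{lem:basic}(1) gives $\tau_i\ge n^{-o(1)}\tau_*$ and $\eps\le Cn^{1+o(1)}\tau_*$. So by \eqref{eq:H},
\[
d\cE[Y]\le\tau_*^2\big(-n^{3-o(1)}+n^{2+o(1)}\big).
\]
The error in \eqref{eq:F} is negligible in comparison, so $dF[Y]>0$.
\end{proof}

\subsection{The size of the necks}

\begin{lem}\label{lem:index}
If $\gamma$ is small enough and $n$ is large, then $\eps\le r^4$ at every critical point of $F$ where $\Hess F$ has at most $k$ positive eigenvalues.
\end{lem}

\begin{proof}
Put $L=\log(1/\eps)$ and $m=k+k_1+1$. Consider the quadratic form
\[
Q(v_1,\dots,v_n)=\Hess\cH(v_1/\tau_1,\dots,v_n/\tau_n).
\]
By \eqref{eq:F} and Lemma \ref{lem:coul}, there is no $m$-dimensional space on which $Q\le-|v|^2$. By \eqref{eq:trace}, the diagonal blocks of $Q$ have trace at most $C_0L$. By \eqref{eq:H}, the block corresponding to two points at distance $d$ has norm at most $Cd^{-2}$. For small $d$ it equals $4\pi d^{-2}(I+o(1))$, where $I$ is an isometry between the tangent planes. All constants in this proof are independent of $\gamma$.

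Suppose that $p_i$ and $p_j$ are at distance $d\le c_0L^{-1/2}$, with $c_0$ small. Take an orthonormal basis $e_1,e_2$ at $p_i$. The values of $Q$ on the two vectors $(e_l,-Ie_l)$, supported on this pair, add up to at most $2C_0L-8\pi d^{-2}$. So $Q\le-d^{-2}$ on one of them.

Now fix $\delta\le c_0L^{-1/2}/2$, and consider the points whose nearest neighbor is at a distance in $[\delta,2\delta)$. They are $\delta$-separated. If there are more than $CmK^2$ of them, we can select $m$ that are $K\delta$-separated. Each of these, with its nearest neighbor, supports a vector as above. The cross terms between the $m$ vectors are at most $C(K\delta)^{-2}$. For $K$ large in terms of $m$, we get $Q\le-c\delta^{-2}|v|^2$ on their span, which is impossible.

There are $O(\log n)$ dyadic scales above $\frac12n^{-4}$. So all but $O(\log n)$ of the points are $\frac12c_0L^{-1/2}$-separated. Comparing areas gives $n-O(\log n)\le CL$. Hence $L\ge c_1n$, with $c_1>0$ independent of $\gamma$. It suffices to take $4\gamma\le c_1$.
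\end{proof}

\section{Proof of main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}
Let $D\subset\Xi$ be a connected block for $\cS$. By hypothesis, $H_*(D,D^-;\mathbb F)\ne0$ for some finite field $\mathbb F$, which we use for all homology groups. By Lefschetz duality, $H_*(D,D^+)\ne0$. Let
\[
B=\{(\xi,\bp):\xi\in D,\ \Theta\le1\},
\]
and let $B^+$ be the part over $D^+$. By Lemma \ref{lem:coll}, $1$ is a regular value of $\Theta$ on each fiber, so $B\to D$ is a bundle with compact fiber.

This bundle need not have a section. We pass instead to a finite regular cover of $D$ on which the monodromy acts trivially on the homology of the fiber. The relative homology of the cover is still nonzero. Otherwise its chain complex would be a bounded acyclic complex of free modules over the group ring, hence contractible, and $H_*(D,D^+)$ would vanish. Critical points upstairs project to critical points with the same index and value, so we keep the same notation for the cover. Let $q\le k$ be the lowest degree with $H_q(D,D^+)\ne0$. The Serre spectral sequence gives
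\[
H_q(B,B^+)\cong H_q(D,D^+)\otimes H_0(\text{fiber})\ne0 .
\]

By Lemma \ref{lem:basic} and \eqref{eq:F}, $F-2a$ is negative and tends to zero in $C^1$ as $n\to\infty$. So for large $n$, a bounded lift of $\nabla a$ increases $F$ over $\partial D$. Along $\{\Theta=1\}$ we use the vector from Lemma \ref{lem:coll}, adding a small multiple of that lift at the corners. A partition of unity gives a field along $\partial B$ which increases $F$, points strictly outward on $B^+$, and points strictly inward on the other faces.

Choose $\delta>0$ with $F<2a-2\delta$ on $B$, and put $B_0=B^+\cup\{F\ge2a_0-\delta\}$. Then $B_0$ lies over the set $D^+\cup\{a>a_0\}$, which the gradient flow of $a$ retracts onto $D^+$. Hence $H_q(B,B^+)\to H_q(B,B_0)$ is injective, and $H_q(B,B_0)\ne0$.

If $F$ is a Morse function, then $B$ is obtained from $B_0$ by attaching one $j$-cell for each critical point outside $B_0$ with $j$ positive Hessian eigenvalues. So there is such a point with $j=q$. In general, we approximate $F$ in $C^2$ by Morse functions and pass to the limit. We obtain a critical point of $F$ with $F<2a_0$ and with at most $q\le k$ positive eigenvalues.

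By Lemma \ref{lem:index} and Theorem \ref{thm:glue}, it gives an embedded minimal doubling with $n$ necks and area less than $2a_0$. This holds for all $n\ge n(D)$. Letting $D$ shrink to $\cS$ slowly as $n\to\infty$, we obtain surfaces $M_n$ whose base points $\xi_n$ approach $\cS$. The sheets of $M_n$ are graphs with $C^1$ norm tending to zero outside the discs $B_{4r}(p_i)$, and the necks have total area tending to zero. This gives the varifold convergence and proves Theorem \ref{thm:main}.

For the corollary, recall that the local degree of $\nabla a$ is the Euler characteristic of $(D,D^-)$. This gives (1). In case (2), $a$ has a local minimum, so (1) applies. If $\cS$ is a closed manifold to which all Jacobi fields are tangent, then it is an isolated family and $a$ is a Morse--Bott function along it. So $H_*(D,D^-;\mathbb Z_2)$ is a shift of $H_*(\cS;\mathbb Z_2)\ne0$, and a subsequence of the $\Sigma_n$ converges. In case (3), take $\cS$ to be the orbit of $\Sigma$ under the identity component of the isometry group, and move each $\Sigma_n$ back to $\Sigma$. \qed

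\subsection{Proof of Theorem \ref{thm:fold}}
Here $k=1$, and $a$ is strictly increasing with $a'(0)=a''(0)=0$. Let $\cV(\xi)=\int_{\Sigma_\xi}V$, computed in $g_\xi$. Since $g_\xi=g+O(\xi^2)$, the hypothesis says that $\cV'(0)>0$. Write $\cV=\cV(0)$, and take $\gamma$ so small that also $4\gamma<2\pi/\cV$.

Fix a small $\delta>0$ and maximize $F$ over $\{-\delta\le\xi\le0,\ \Theta\le1\}$. The maximum is less than $2a_0$. It is not attained where $\Theta=1$, by Lemma \ref{lem:coll}. For large $n$ it is not attained at $\xi=-\delta$ either. If we exclude $\xi=0$, the maximum is an interior critical point, and we conclude as before by letting $\delta\to0$. So suppose that it is attained at $(0,\bp)$.

\emph{Step 1: we have $\log(1/\eps)\ge2\pi n/\cV-o(n)$.} By \eqref{eq:F}, $\cE(0,\bp)$ is at most twice the value of $\cE$ at any competitor. By Lemma \ref{lem:basic}(2), it therefore suffices to prove this bound for one configuration. Choose one whose points are $cn^{-1/2}$-separated and whose empirical measures converge to $V\,dA/\cV$. Let $u$ have mean $1$ and solve
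\[
\Delta u=\frac{\cV}n\sum_i\sigma_i-V .
\]
By the separation and the weak convergence, the contribution to $u-1$ of everything except the nearest circle tends to zero uniformly. So $\frac12\le u\le1+o(1)$, and $u=1-\gamma\cV/2\pi+o(1)$ on the circles. Testing \eqref{eq:w} with $u$ gives
\[
\int w\big(V(1-u)+\mu u\big)+\sum_i\int\Big(2\pi\tau(w)u-\frac\cV nw\Big)d\sigma_i=0 .
\]
Testing it with $1$, and using $V>0$, gives $\int w\le C\mu\int w+\frac Cn\sum\int w\,d\sigma_i$. Combining these, we find a point on one of the circles at which $2\pi u\,\tau(w)/w\le(\cV+o(1))/n$. Since $w/\tau(w)=\log(1/\eps)-\gamma n+o(n)$, this is the claimed bound. In particular, $\eps\le r^4$ and $\mu=0$ at $(0,\bp)$.

\emph{Step 2: $w$ is nearly constant.} Let $s=n^{-6}$. Define $v=1$ outside the discs $B_s(p_i)$, and
\[
v=\frac{\log(2\max(d,r)/\tau_i)}{\log(2s/\tau_i)}\quad\text{on }B_s(p_i).
\]
Then $c\le v\le1$. The left side of \eqref{eq:gs} equals
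\[
\sum_i\frac{2\pi}{\log(2s/\tau_i)}-\cV+o(1),
\]
which is at most $o(1)$ by Step 1. The right side equals $\int v^2|\nabla\log(w/v)|^2$. As $w\le C\eps$, it follows that $w/\eps$ converges in $L^2$ to $\area(\Sigma)^{-1/2}$, and that the Dirichlet energy of $w$ outside the discs $B_s(p_i)$ is $o(\eps^2)$.

\emph{Step 3: conclusion.} Since $w$ is critical for $\Phi$,
\[
\partial_\xi\cE=-\partial_\xi\int(|\nabla w|^2-Vw^2),
\]
where $w$ is held fixed in the identification of Section \ref{sec:energy}. In that identification, the $\xi$-derivative of the metric is bounded, and is $O(s^2)$ on the discs $B_s(p_i)$. The identification changes the $\xi$-derivative of $V\,dA$ by a bounded amount on a set of measure $o(1)$. So Step 2 gives
\[
\partial_\xi\cE=\eps^2\big(\cV'(0)/\area(\Sigma)+o(1)\big).
\]
As $a'(0)=0$, we get $\partial_\xi F<0$ at $(0,\bp)$. This contradicts maximality on $\{\xi\le0\}$. \qed

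\subsection{Proof of Theorem \ref{thm:obstr}}
Use Fermi coordinates $(x,t)$ for $g$ about $\Sigma$, and extend functions and vector fields on $\Sigma$ independently of $t$. For a $2$-plane $T$, let $\omega$ be the projection of $\nabla t$ to $T$. Since $\kappa f>0$ almost everywhere, the operator $J+\kappa f/(2\Lambda)$ has first eigenvalue $\lambda_*>0$ if $\Lambda>0$ is small. Let $\phi>0$ be its first eigenfunction. Put $Y=-\nabla^\Sigma\log\phi$ and
\[
X=f\partial_t-t\nabla^\Sigma f+\Lambda(t\partial_t+t^2Y).
\]
Because $\Sigma$ is totally geodesic, the induced metrics on the level sets of $t$ are constant up to $O(t^2)$, and
\[
\tr_T\Hess t=-Vt+\tfrac12\kappa t^2+O\big(|t|(t^2+|\omega|^2)\big).
\]
For any field $Y'$ on $\Sigma$, we have $\dv_TY'=\dv_\Sigma Y'+O(t^2+|\omega|^2)$. So modulo $O(|t|(t^2+|\omega|^2))$, uniformly in $T$,
\begin{align*}
\dv_T(f\partial_t-t\nabla^\Sigma f)&\equiv t\,Jf+\tfrac12\kappa ft^2=\tfrac12\kappa ft^2,\\
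\dv_T(t\partial_t+t^2Y)&\equiv|\omega|^2-Vt^2+2t\langle Y,\omega\rangle+t^2\dv_\Sigma Y\equiv|\omega+tY|^2+t^2\,J\phi/\phi .
\end{align*}
Hence $\dv_TX\equiv\Lambda(|\omega+tY|^2+\lambda_*t^2)$. On a small neighborhood of $\Sigma$, we conclude that
\begin{equation}\label{eq:pos}
\dv_TX\ge c\,(t^2+|\omega|^2)\qquad\text{for every plane }T.
\end{equation}
A stationary varifold supported in this neighborhood has zero first variation along $X$, so $t=0$ on its support.

For $(g',\Sigma',f')$ near $(g,\Sigma,f)$, define $X'$ by the same formula in Fermi coordinates about $\Sigma'$, with the same $\Lambda$ and $Y$. The computation above, carried only to first order, uses only that $\Sigma'$ is minimal and that $f'$ is a Jacobi field. It shows that $\dv_TX'$ vanishes to second order along $\{t=0,\ \omega=0\}$ in the Grassmann bundle. This function is $C^2$-close to $\dv_TX$, so \eqref{eq:pos} persists. By the monotonicity formula, varifold convergence of minimal surfaces implies Hausdorff convergence. So neither $\Sigma$ nor $\Sigma'$ is a limit of other minimal surfaces, with any multiplicity.

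For the examples, let $g=e^{2h}g_{\rm round}$, where $h=h_2x_4^2+h_3x_4^3$ for smooth functions $h_2,h_3$ that are even in $x_4$. The equator is totally geodesic. Expanding the area element of its parallel surfaces gives
\[
V=2-4h_2,\qquad\kappa=12h_3 .
\]
Taking $h_2=0$, $h_3=\delta x_1$ and $f=x_1$ proves (1).

For (2), choose $h_2$ small so that the second eigenvalue of $J$ is simple and equal to zero. This is done by splitting the triple eigenvalue of the round equator and then adding a constant. Let $f$ be a normalized eigenfunction, and take $h_3=\delta f$ on the equator, with $\delta>0$ small. Then $g$ has positive curvature, $\kappa f>0$ almost everywhere, and
\[
a'''(0)=\int\kappa f^3>0 .
\]
For $g'$ near $g$, the reduction of Section \ref{sub:red} gives a function $a_{g'}$, and $a_{g'}''$ has a unique zero $\xi(g')$ near $0$. The function $g'\mapsto a_{g'}'(\xi(g'))$ has nonzero derivative along the path $(1+s\rho)g$. So its zero set is a smooth hypersurface through $g$. For $g'$ in this hypersurface, $\Sigma_{\xi(g')}$ is a minimal sphere of index one and nullity one, with a Jacobi field close to $f$. The persistence statement applies to it. \qed

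\begin{remark}\label{rem:both}
In the last example, keep $h_2$ and vary $h_3$. The Jacobi operator does not change. We have $a'''(0)=\int\kappa f^3$, and the first variation in Theorem \ref{thm:fold} equals $-\int\kappa f$. Since $f$ and $f^3$ are linearly independent, $h_3$ can be chosen so that both numbers are positive. The equator is then still an inessential critical point of cubic type, but it can be doubled with every large number of necks.
\end{remark}

\end{document}
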